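\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\mathrm{d}}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\Abs}{Abs}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A degree-genus formula for flows on the $3$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the asymptotic genus of the orbits of an arbitrary smooth
flow on the $3$-sphere. For a non-periodic ergodic measure of helicity
$h$, a typical orbit of duration $T$ closes up to a knot of genus
$|h|T^2/2+o(T^2)$. This was previously known for right-handed flows.
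For links sampled from a non-ergodic measure, the slice genus is still
governed by the helicity, but the genus is governed by a different
invariant. In the volume-preserving case this invariant is the infimum
of $\int|\alpha\wedge\rmd\alpha|$ over the primitives $\alpha$ of the
flux form.
\end{abstract}

\maketitle

\section{Introduction}
The genus of a link of periodic orbits limits how simple a surface of
section with that boundary can be. For the Hopf flow, $d$ fibres bound a
global surface of section of genus $(d-1)(d-2)/2$, a fact that
Albers--Geiges--Zehmisch~\cite{agz} turned into a proof of the
degree-genus formula for plane curves. Albach--Geiges~\cite{alge}
computed the genus of positive sections for all Seifert fibrations. On
$S^3$, their formula says that $k$ regular fibres bound a section of
genus $\alpha_1\alpha_2k^2/2+O(k)$, where $\alpha_1\alpha_2$ is the
linking number of two such fibres. How much of this survives for a flow
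that has no fibration, and perhaps no surface of section?

This question belongs to Arnold's programme of studying vector fields
through knot invariants of their long orbits; see \cite{arkh,deho,ghys07}
for surveys. Arnold~\cite{arno} and Vogel~\cite{voge} identified the
asymptotic linking number with the helicity. For ergodic
volume-preserving fields, Gambaudo--Ghys~\cite{gagh} showed that the
signature is asymptotically proportional to the helicity.
Baader~\cite{baad} extended this to a large class of concordance
invariants and to the slice genus. These arguments use that the
invariants change little under a crossing change or a saddle move, and
the Seifert genus has no such property. To our knowledge, the only
general result on its growth is due to Dehornoy--Rechtman~\cite{dere}.
They treat the right-handed flows of Ghys~\cite{ghys09}, where periodic
orbits bound Birkhoff sections whose genus can be computed from boundary
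data.

In this paper we settle the question for every smooth flow on~$S^3$. The
vector field may have zeros, and it need not preserve a volume form. For
knots $K$ of duration $T$ that equidistribute towards a non-periodic
ergodic measure~$\mu$, we prove
\[ 2\,\mathrm{genus}(K)=|\Hel(\mu)|\,T^2+o(T^2).\]
In particular, the genus is $o(T^2)$ when the helicity vanishes, however
many crossings the knot has.

We also treat measures that are not ergodic. The helicity is the integral
of a function~$\lambda$, which records how an orbit links with~$\mu$. For
links sampled from~$\mu$, the slice genus is governed by
$|\int\lambda\,\rmd\mu|$ and the genus by $\int|\lambda|\,\rmd\mu$.
Moreover, up to an error $o(T^2)$, each such link is cobordant to a link
of Hopf fibres or its mirror image. The precise statement is
Theorem~\ref{thm:main}.

The main step is the upper bound on the genus. We span the link by
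singular discs and cancel their sheets in pairs along thin flow tubes.
Each cancellation has bounded cost and removes a number of punctures
proportional to~$T$. A theorem of Gabai then supplies an embedded
surface. Singular surfaces were applied to the crossing numbers of vector
fields by Freedman--He~\cite{frhe}. Our lower bound builds on the flow
boxes of \cite{gagh} and the saddle moves of~\cite{baad}.

\section{Linking numbers of invariant measures}
Let $X$ be a smooth vector field on the unit sphere $S^3\subset\R^4$,
with flow~$\varphi_t$. The letter $C$ denotes constants that depend only
on $X$ and on the total mass of the measure under consideration.
Geodesic segments are understood to be shorter than~$\pi$.

\subsection{Crossings}
For $p\in S^3$, project $S^3\setminus\{\pm p\}$ to a $2$-sphere along the
great half-circles from $p$ to~$-p$. Of two points on the same
half-circle, the one nearer to $p$ lies \emph{over} the other. Mean
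values refer to the uniform probability measure in~$p$.

Let $a,b$ be oriented, piecewise smooth curves, with points $x(s)$ and
$y(t)$ at spherical distance~$\theta$. Set
\[ \omega=\kappa(\theta)\det(x,\dot x,y,\dot y)\,\rmd s\,\rmd t,\qquad
\kappa(\theta)=\frac{(\pi-\theta)\cos\theta+\sin\theta}{4\pi^2\sin^3\theta}.\]
This is the Gauss integrand of~$S^3$, see \cite{degl,kupe}. The point $x$
lies over $y$ precisely when
\[ p=\frac{\sin(u+\theta)\,x-\sin(u)\,y}{\sin\theta}
\quad\text{for some $u\in(0,\pi-\theta)$}.\]
The map $(s,t,u)\mapsto p$ has absolute Jacobian
$\sin(u+\theta)\sin(u)\,|\det(x,\dot x,y,\dot y)|/\sin^3\theta$.
Integrating over~$u$, we find that
\[ \cro(a,b):=\int_{a\times b}|\omega| \]
is the mean number of crossings of $a$ over~$b$. If the crossings are
counted with sign, the mean is $\int_{a\times b}\omega$. For disjoint
closed curves this is the linking number $\lk(a,b)$.

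The function $\kappa$ is continuous on $(0,\pi]$ and bounded by
$C\theta^{-3}$. Hence, for curves at distance at least $\rho$ from each
other,
\begin{equation}
\label{eqn:far}
\cro(a,b)\leq C\rho^{-2}\,\mathrm{length}(a)\,\mathrm{length}(b).
\end{equation}
Two geodesic segments cross at most once in a generic projection.

\subsection{Orbit pieces}
Let $\ell>0$ be a Lipschitz constant for $X\colon S^3\rightarrow\R^4$.
The unit tangent vector of a non-constant orbit moves with speed at
most~$\ell$. By Fenchel's theorem, closed orbits have period at least
$2\pi/\ell$. Fix a positive $t_0<\pi/\ell$. A \textbf{piece} is a
non-constant orbit segment of duration at most~$2t_0$; pieces are
embedded. Integrals along orbits are taken with respect to time. Put
\[ G(x,y)=\kappa(\theta)\det\bigl(x,X(x),y,X(y)\bigr),\qquad G(x,x)=0.\]
This function is symmetric in $x$ and~$y$.

\begin{lem}
\label{lem:piece}
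For every piece $a$ and every $y\in S^3$, the radial projection of $a$
from $y$ to a unit sphere in $\R^4$ has length at most~$C$, and
$\int_a|G(\cdot,y)|\leq C$.
\end{lem}

\begin{proof}
After cutting $a$ at~$y$, we may assume that it avoids~$y$. The unit
vector $e=(x-y)/|x-y|$ moves straight towards the unit tangent vector
of~$a$. So the angle $\beta\in[0,\pi]$ between the two satisfies
$\dot\beta\leq\ell-|\dot e|$, and $\int|\dot e|\leq2\ell t_0+\pi$. For
the second claim, observe that
\[ \det\bigl(x,X(x),y,X(y)\bigr)=\det\bigl(x,X(x),y-x,X(y)-X(x)\bigr).\]
It follows that $|G(x,y)|\leq C|X(x)\wedge(x-y)|/|x-y|^2=C|\dot e|$.
\end{proof}

We shall close up orbit segments in two ways. Call a geodesic segment $b$
\textbf{$c$-transverse}, where $c>0$, if some linear form $\xi$ of norm
$1$ on $\R^4$ vanishes on $b$ and satisfies $\xi(X)\geq c$ along~$b$.

\begin{lem}
\label{lem:closing}
Let $a$ be a piece.
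\begin{itemize}
\item[(i)] For every $y\in S^3$, the average of $\cro(a,[y,q])$ over
$q\in S^3$ is at most~$C$.
\item[(ii)] For $c$-transverse segments $b$, the number $\cro(a,b)$ is
bounded in terms of $c$ and~$X$.
\end{itemize}
\end{lem}

\begin{proof}
Crossings of $a$ with a geodesic segment come from points where $a$ meets
the great sphere spanned by the segment and~$p$.

(i) This sphere is uniformly distributed among the great spheres
through~$y$. By Crofton's formula we have to bound the length of the
image of $a$ in the unit sphere of~$y^\perp$. On the hemisphere centred
at $\pm y$, this image is obtained from the radial projection from
$\pm y$ by a Lipschitz map. Now apply Lemma~\ref{lem:piece}.

(ii) Fix a distance that is small in terms of~$c$. The part of $a$
further than this from $b$ is dealt with by~\eqref{eqn:far}. The rest is
covered by a bounded number of orbit segments that cross $\{\xi=0\}$ and
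along which $\dot\xi\geq c/2$. Complete $\xi$ to an orthonormal pair
$\xi,\zeta$ of linear forms vanishing on~$b$. We have to bound the
variation of the angle of $(\xi,\zeta)$ along such a segment. With $\xi$
as the parameter, $\zeta$ has bounded first and second derivatives. Write
$\zeta_0=\zeta(0)$. The variation is
\[ \int\frac{|\zeta-\xi\zeta'|}{\xi^2+\zeta^2}\,\rmd\xi\leq
\mathrm{const}\int\frac{|\zeta_0|+\xi^2}{\zeta_0^2+\xi^2}\,\rmd\xi,\]
and this is bounded independently of~$\zeta_0$.
\end{proof}

\subsection{Links of orbits}
A finite invariant Borel measure $\mu$ is \textbf{diffuse} if the zero
set of $X$ and every single orbit have measure zero. An ergodic measure
is diffuse unless it is carried by a zero or by a closed orbit.

Let $\mu$ be diffuse, and let $T_n\rightarrow\infty$. Consider oriented
links $L_n=O_n\cup\Gamma_n$. Here $O_n$ is a finite union of orbit
segments and closed orbits, oriented by the flow, and $\Gamma_n$ is a
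union of geodesic segments that close them up. We say that the $L_n$
\textbf{approximate} $\mu$ if the following hold.
\begin{itemize}
\item[(L1)] The time measure on $O_n$, divided by $T_n$, converges weakly
to~$\mu$.
\item[(L2)] $\Gamma_n$ consists of $o(T_n)$ segments, and
$\cro(\Gamma_n,O_n)=o(T_n^2)$.
\end{itemize}
Condition (L2) plays the role of Arnold's system of short paths. It is
void for links of periodic orbits.

From now on we write $T$ for~$T_n$. The link $L_n$ has $O(T)$ components.
We subdivide $O_n$ into pieces, all but $o(T)$ of which have duration at
least~$t_0$. Let $N_n(y,\rho)$ be the number of these pieces that meet
the ball of radius $\rho$ about~$y$, and set
\[ \eta(\rho)=\limsup_{n\rightarrow\infty}\,\sup_y N_n(y,\rho)/T.\]

\begin{lem}
\label{lem:psi}
We have $\eta(\rho)\rightarrow0$ as $\rho\rightarrow0$. The function
$\psi(y)=\int G(x,y)\,\rmd\mu(x)$ is continuous, and
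$T^{-1}\int_{O_n}G(\cdot,y)$ converges to $\psi(y)$ uniformly in~$y$. For
large $n$ and all~$y$,
\begin{equation}
\label{eqn:bound}
\int_{O_n}|G(\cdot,y)|\leq CT.
\end{equation}
\end{lem}

\begin{proof}
Let $Z(y,\rho)$ be the image of the closed $\rho$-ball about $y$ under
the flow for times in $[-2t_0,2t_0]$. Since orbits have measure zero,
compactness gives $\sup_y\mu(Z(y,\rho))\rightarrow0$ as
$\rho\rightarrow0$. A piece meeting the ball lies in $Z(y,\rho)$.
Covering $S^3$ by finitely many $\rho$-balls and using (L1), we obtain
$t_0\,\eta(\rho)\leq\sup_y\mu(Z(y,2\rho))$.

By Lemma~\ref{lem:piece}, the $\rho$-ball about $y$ contributes at most
$CN_n(y,\rho)$ to $\int_{O_n}|G(\cdot,y)|$. This proves
\eqref{eqn:bound}. By the same lemma and the invariance of~$\mu$, the
ball contributes at most $C\mu(Z(y,\rho))$ to
$\int|G(\cdot,y)|\,\rmd\mu$. So we may cut off $G$ near the diagonal at
the price of uniformly small errors. For the resulting continuous kernel
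the claims follow from~(L1).
\end{proof}

\subsection{Helicity}
By the ergodic theorem, the limit
\[ \lambda(x)=\lim_{S\rightarrow\infty}\frac1S\int_0^S
\psi(\varphi_t(x))\,\rmd t \]
exists $\mu$-almost everywhere and in $L^1(\mu)$. It is the asymptotic
linking number of the orbit of $x$ with~$\mu$. The \textbf{helicity} and
the \textbf{absolute helicity} of $\mu$ are
\[ \Hel(\mu)=\iint G\,\rmd\mu\,\rmd\mu=\int\lambda\,\rmd\mu,\qquad
\Abs(\mu)=\int|\lambda|\,\rmd\mu.\]
For a volume form, $\Hel$ is the classical helicity; see
Section~\ref{subsection:volume}. For other measures,
compare~\cite{coit,ghys09}.

\section{The genus of links of orbits}
Write $g(L)$ for the least genus of a connected Seifert surface of an
oriented link~$L$. Write $g_4(L)$ for the least genus of a smooth,
connected, oriented surface in the $4$-ball with boundary~$L$. Let
$\dist(L,L')$ be the least number of oriented saddle moves, births and
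deaths needed to pass from $L$ to~$L'$. A crossing change takes two such
moves.

For $d\geq0$, let $H_d$ be the link of $d$ Hopf fibres, and let $H_{-d}$
be its mirror image.

We call an approximating sequence \textbf{sorted} if $L_n$ is the
disjoint union of sublinks $L_n^+$ and $L_n^-$ that approximate, with the
same $T_n$, measures $\mu^+$ and $\mu^-$ such that $\pm\lambda\geq0$
holds $\mu^\pm$-almost everywhere. If $\lambda$ does not change sign,
every approximating sequence is sorted, with one sublink empty. Every
diffuse measure has sorted approximations, see Example~\ref{ex:random}.

\begin{thm}
\label{thm:main}
Let $\mu$ be a diffuse invariant measure of a smooth flow on~$S^3$, and
let the links $L_n$ approximate~$\mu$.
\begin{itemize}
\item[(a)] If $d_n$ are integers with $d_n|d_n|/T_n^2\rightarrow\Hel(\mu)$,
then $\dist(L_n,H_{d_n})=o(T_n^2)$. Consequently,
\[ \lim_{n\rightarrow\infty}\frac{2g_4(L_n)}{T_n^2}=|\Hel(\mu)|.\]
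\item[(b)] The genus satisfies
\[ \limsup_{n\rightarrow\infty}\frac{2g(L_n)}{T_n^2}\leq\Abs(\mu).\]
\item[(c)] If the sequence is sorted, then
$2g(L_n)/T_n^2\rightarrow\Abs(\mu)$.
\end{itemize}
\end{thm}

For ergodic volume-preserving fields, the statement about $g_4$ is
essentially due to Baader~\cite{baad}.

For a point $x$ on a non-closed orbit, let $K(x,T)$ be a knot obtained by
closing up $\varphi_{[0,T]}(x)$ subject to~(L2). By
Lemma~\ref{lem:closing}~(i), joining both ends to a random point of $S^3$
achieves this with probability tending to~$1$. By
Lemma~\ref{lem:closing}~(ii), one may also close up inside a fixed flat
transverse disc at the times of return to that disc.

\begin{cor}
\label{cor:ergodic}
Let $\mu$ be an ergodic probability measure that is not carried by a zero
or a closed orbit. Then, for $\mu$-almost every~$x$,
\[ \lim_{T\rightarrow\infty}\frac{g(K(x,T))}{T^2}=
\lim_{T\rightarrow\infty}\frac{g_4(K(x,T))}{T^2}=\frac12|\Hel(\mu)|.\]
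The same holds for any sequence of periodic orbits that equidistribute
towards~$\mu$, with $T$ the period.
\end{cor}

\begin{proof}
Birkhoff's theorem gives (L1), and $\lambda$ is constant by ergodicity.
\end{proof}

By ergodic decomposition, the asymptotic genus therefore exists at almost
every non-periodic point, for any invariant measure.

\section{Flow tubes}
\label{section:tubes}
Fix $\varepsilon>0$. We shall prove the estimates in (a) and (b) up to an
error $C\varepsilon T^2$ along a subsequence. This suffices, since the
argument applies to every subsequence. In particular, we may assume that
$\sum_n\mathrm{length}(\Gamma_n)/T_n<\infty$.

\subsection{Construction of the tubes}
The non-singular points have full measure. So there is a finite union
$\Sigma$ of disjoint flat squares, transverse to~$X$, such that the
orbits through its interior have measure greater than
$\mu(S^3)-\varepsilon$. Here `flat' means contained in a great sphere,
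with geodesic sides. Near each square we use central projection as a
chart, so that geodesics become straight lines.

Near $\Sigma$, the measure $\mu$ is the product of time and a finite
measure $\nu$ on $\Sigma$ without atoms. We may assume
$\nu(\partial\Sigma)=0$. Cut $\Sigma$ along segments of $\nu$-measure
zero into open convex \textbf{cells} of diameter at most~$\delta$, and
number the cells. The size $\delta$ will be chosen in
Proposition~\ref{prop:tubes}.

Almost every orbit meeting $\Sigma$ avoids the cell boundaries. By
recurrence, it returns infinitely often, in both time directions, to the
cell of least number that it meets. For a point $x$ of such an orbit in
that cell, let $\tau(x)$ be the time of first return to the cell, $P(x)$
the point of return, and $a_x$ the orbit segment from $x$ to $P(x)$.
These segments partition the orbits in question.

Choose a compact set $K$ of such points with
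$\int_K\tau\,\rmd\nu>\mu(S^3)-2\varepsilon$. The first return data
$\tau$, $P$ and $a_x$ extend smoothly to a neighbourhood of~$K$. If the
neighbourhood is small, segments starting in different cells are disjoint
by compactness. Distinct segments starting in the same cell meet at most
in their end points.

Let $r>0$ be small. By the Vitali covering theorem for Radon measures
\cite[Theorem~2.8]{matt}, there are finitely many disjoint closed round
discs $D_j$ in this neighbourhood, centred in $K$ and of radius at
most~$r$, such that the \textbf{tubes}
\[ V_j=\bigcup_{x\in D_j}a_x \]
have total measure greater than $\mu(S^3)-3\varepsilon$. The
\textbf{side} of $V_j$ is the union of the $a_x$ with
$x\in\partial D_j$. We may require in addition:
\begin{itemize}
\item[(S1)] $\nu(\partial D_j)=0$, and $\partial D_j$ misses the
countably many orbits that contribute to some~$O_n$.
\item[(S2)] $\Gamma_n$ meets the side of $V_j$ transversely in $o(T)$
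points.
\end{itemize}
Indeed, for a given centre these conditions hold for almost every radius.
For (S2), use Sard's theorem and the area formula: the number of
intersection points, integrated over the radius, is at most a constant
times $\mathrm{length}(\Gamma_n)$.

A \textbf{strand} of $L_n$ is a segment $a_x\subset O_n$ with
$x\in\bigcup D_j$. By (L1), the counting measure of the initial points of
the strands, divided by~$T$, converges weakly to the restriction of $\nu$
to $\bigcup D_j$. In particular, the number $m_j$ of strands in $V_j$
satisfies $m_j/T\rightarrow\nu(D_j)$. For large~$n$, the part of $O_n$
outside the strands has duration less than $4\varepsilon T$.

\subsection{Closing the strands}
Thicken each cell to a slab between two parallel planes. The slabs may be
as thin as we like, depending on~$n$. Take a strand $a_x$ with
$P(x)\neq x$. Remove its two ends inside the slab, and join the new end
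points by a path of two geodesic segments. We choose this path to cross
the slab monotonically, in general position, and very close in position
and direction to the segment $[P(x),x]$. Strands with $P(x)=x$ are left
as they are.

Each strand $a_i$ thereby gives a knot~$k_i$, and these knots form a
link~$L_n'$. Write
\[ L_n=A\cup B,\qquad L_n'=A\cup B',\]
where $A$ is the union of the shortened strands. Let $R(p)$ be the number
of crossings in the projection of $A\cup B\cup B'$ that involve
$B\cup B'$. In the slab of a cell~$Q$, the link $L_n'$ is a braid. Let
$N_Q$ be its number of strings. Finally, set
$l_i=\lk(k_i,L_n'\setminus k_i)$.

\begin{prop}
\label{prop:tubes}
If $\delta$ is sufficiently small, the following hold for every small $r$
and all sufficiently large~$n$.
\begin{itemize}
\item[(i)] The mean of $R$ is at most $C\varepsilon T^2$.
\item[(ii)] $\sum_QN_Q^2\leq\varepsilon T^2$.
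\item[(iii)] $\bigl|\sum_il_i-\Hel(\mu)T^2\bigr|\leq C\varepsilon T^2$.
\item[(iv)] $\sum_i|l_i|\leq(\Abs(\mu)+C\varepsilon)T^2$.
\end{itemize}
\end{prop}

\begin{proof}
(i) By \eqref{eqn:bound} and (L2) we have
$\cro(B,L_n)\leq C\varepsilon T^2$. In the rest of this part, implied
constants may depend on~$\Sigma$, but not on $\delta$ or~$r$. The set
$B'$ consists of $O(T)$ segments of length at most $2\delta$. They are
$c$-transverse for some $c$ depending only on~$\Sigma$.

Let $b$ be one of them. By~\eqref{eqn:far}, the pieces of $O_n$ and the
segments of $B'$ further than $\delta^{1/3}$ from $b$ contribute
$O(\delta^{1/3})T$ to $\cro(b,O_n\cup B')$. The remaining ones contribute
a bounded amount each, by Lemma~\ref{lem:closing}~(ii). Their number is
$O(\eta(2\delta^{1/3}))T+o(T)$, since each piece contains a bounded
number of end points of strands. Also $\cro(b,\Gamma_n)=o(T)$. Summing
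over $b$ and using Lemma~\ref{lem:psi}, we obtain
$\cro(B',L_n\cup B')\leq\varepsilon T^2$ for small~$\delta$.

(ii) We have $N_Q\leq(\nu(Q)+o(1))T$. Since $\nu$ has no atoms,
$\max_Q\nu(Q)$ tends to zero with~$\delta$.

(iii) Compare the Gauss integral for $l_i$ with
$\int_{a_i\times O_n}\omega$. The differences come from $B$, from $B'$,
and from $a_i\times a_i$. The last terms add up to $O(T)$ by
Lemma~\ref{lem:piece}. Hence (i) and Lemma~\ref{lem:psi} give
\begin{equation}
\label{eqn:li}
\sum_i\Bigl|l_i-T\int_{a_i}\psi\Bigr|\leq C\varepsilon T^2.
\end{equation}
Now use $|\psi|\leq C$ and $T^{-1}\int_{O_n}\psi\rightarrow\Hel(\mu)$.

(iv) Choose $S$ such that the time average
$\psi_S=\frac1S\int_0^S\psi\circ\varphi_t\,\rmd t$ satisfies
$\int|\psi_S|\,\rmd\mu\leq\Abs(\mu)+\varepsilon$. This choice does not
depend on~$\delta$. The function $\psi_S-\psi$ is the derivative along
the flow of the continuous function
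\[ f=\frac1S\int_0^S(S-t)\,\psi\circ\varphi_t\,\rmd t.\]
Therefore
\[ \Bigl|\int_{a_x}\psi\Bigr|\leq\int_{a_x}|\psi_S|+|f(P(x))-f(x)|.\]
There are at most $(\nu(\Sigma)+o(1))T$ strands, and $P(x)$ is
$\delta$-close to~$x$. So for small $\delta$ the last terms add up to at
most $\varepsilon T$. The claim follows from (L1) and~\eqref{eqn:li}.
\end{proof}

We fix such a~$\delta$. The radius $r$ is still at our disposal.

\section{Seifert surfaces}
In this section we prove Theorem~\ref{thm:main}~(b).

\subsection{Singular surfaces}
For a compact oriented surface~$F$, let $\chi_-(F)$ be the sum of $-\chi$
over its components of negative Euler characteristic. We use the
following theorem of Gabai \cite[Corollary~6.18]{gaba}. If $E$ is a
compact oriented $3$-manifold, and a class in $H_2(E,\partial E)$ is
represented by a map $(F,\partial F)\rightarrow(E,\partial E)$, then it is
represented by an embedded surface $F'$ with $\chi_-(F')\leq\chi_-(F)$.

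Suppose that $F\rightarrow S^3$ is a singular surface with oriented
boundary~$L$, immersed along its boundary, whose interior meets $L$
transversely in $N$ points. Removing a thin neighbourhood of $L$
punctures $F$ at these points. The result represents the class of a
Seifert surface in the link exterior. An embedded representative of this
class becomes a connected Seifert surface after capping off superfluous
boundary curves and joining components by tubes. Hence
\begin{equation}
\label{eqn:gabai}
2g(L)\leq\chi_-(F)+N+C\,|L|,
\end{equation}
where $|L|$ is the number of components.

For a given~$p$, the \textbf{curtain} of a curve is the singular surface
swept out by the half-circle arcs that run from its points down to~$-p$.
For generic~$p$, the curtain of $L_n$ consists of one singular disc for
each component. Its interior meets $L_n$ transversely in the lower point
of each crossing, with the sign of that crossing (up to an overall
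convention).

\subsection{Clean crossings}
Call an ordered pair of tubes $(V_j,V_{j'})$ \textbf{clean} for $p$ if
the following holds. For every $x'\in D_{j'}$, the preimage of $V_j$ in
the domain of the curtain of $a_{x'}$ is a union of disjoint interior
discs, depending continuously on~$x'$. Each of these discs maps to a
cross-section of $V_j$ that avoids the ends of the tube and meets every
$a_x$, $x\in D_j$, transversely and exactly once.

For a clean pair, the number and the signs of the crossings of $a_{x'}$
over $a_x$ do not depend on $x$ or~$x'$. Let $U(p)$ be the number of
crossings of a strand over a strand whose tubes do not form a clean pair.

\begin{lem}
\label{lem:clean}
If $r$ is small, the mean of $U$ is at most $\varepsilon T^2$ for
large~$n$.
\end{lem}

\begin{proof}
We work in a fixed small compact neighbourhood of~$K$. For points $x,x'$
in it, let $u_r(x,x')$ be the mean number of crossings of $a_{x'}$
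over~$a_x$, where we count only those $p$ for which the tubes over the
$2r$-discs about $x$ and $x'$ are not clean. These numbers are uniformly
bounded by Lemma~\ref{lem:piece}.

Suppose that $x$ and $x'$ lie on different orbits. For almost every~$p$,
the segment $a_x$ meets the curtain of $a_{x'}$ only transversely, in
finitely many points that are interior to both. All sufficiently thin
tubes about the two segments are then clean. So $u_r(x,x')\rightarrow0$
as $r\rightarrow0$, by dominated convergence. Pairs on a common orbit
have $(\nu\times\nu)$-measure zero. We can therefore choose $r$ such that
$\iint u_r\,\rmd\nu\,\rmd\nu<\varepsilon$.

Now fix the tubes. For $(x,x')\in D_j\times D_{j'}$, let $u(x,x')$ be the
mean number of crossings of $a_{x'}$ over~$a_x$, counted only for those
$p$ for which $(V_j,V_{j'})$ is not clean. Then $u\leq u_r$. On
$D_j\times D_{j'}$, the function $u$ differs from $\cro(a_{x'},a_x)$ by a
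constant. Thus it is bounded, and continuous almost everywhere. The mean
of $U$ is the sum of $u$ over all pairs of strands. Divided by $T^2$,
this converges to $\iint u\,\rmd\nu\,\rmd\nu<\varepsilon$.
\end{proof}

\subsection{Cancelling sheets}
\begin{proof}[Proof of Theorem~\ref{thm:main}~(b)]
Let $p$ be generic, and let $F_0$ be the curtain of~$L_n$. A
\textbf{sheet} of $V_j$ is one of the discs in $F_0$ that arise from a
strand of a tube $V_{j'}$ with $(V_j,V_{j'})$ clean. The sheets are
disjoint in the domain of~$F_0$. Each sheet of $V_j$ is punctured once by
each of the $m_j$ strands in~$V_j$, always with the same sign.

Let $h_j$ be the number of sheets of~$V_j$, counted with this sign. Let
$s(p)$ be the total number of sheets in all the tubes. The tubes are
fixed and there are $O(T)$ strands, so the mean of $s$ is $O(T)$.

In each tube, match positive with negative sheets until only $|h_j|$
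sheets are left. Replace each matched pair by the singular annulus in the
side of $V_j$ that joins their boundaries along flow lines. Since the two
sheets have opposite signs, the result $F$ is again an oriented singular
surface with boundary~$L_n$. It satisfies $\chi_-(F)\leq s$. The annuli
miss $O_n$ by~(S1), and each of them meets $\Gamma_n$ in $o(T)$ points
by~(S2). So the number of punctures of $F$ is at most
\[ \sum_jm_j|h_j|+U+R+s\cdot o(T).\]

Let $a_i$ be a strand in~$V_j$. The number $l_i$ is the signed count of
the crossings of $L_n'\setminus k_i$ over~$k_i$. It differs from $h_j$
only through crossings over $k_i$ or $a_i$ that are counted by $U$
or~$R$. Summing over all strands gives
\[ \sum_jm_j|h_j|\leq\sum_i|l_i|+U+R.\]
Together with \eqref{eqn:gabai}, this yields
\[ 2g(L_n)\leq\sum_i|l_i|+2(U+R)+s\cdot o(T)+O(T) \]
for almost every~$p$. Now take the mean over~$p$, and apply
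Proposition~\ref{prop:tubes} and Lemma~\ref{lem:clean}.
\end{proof}

\section{Cobordisms with Hopf links}
We keep the notation of Section~\ref{section:tubes}. The link $L_n$ will
be changed first into~$L_n'$, then into a cable of a fixed link, and
finally into a Hopf link.

\subsection{Removing the stray arcs}
\begin{lem}
\label{lem:stray}
For large $n$ we have $\dist(L_n,L_n')\leq C\varepsilon T^2$.
\end{lem}

\begin{proof}
Choose a generic $p$ with $R(p)\leq C\varepsilon T^2$. Let $Z$ be the
link formed by $B'$ and a reversed copy of~$B$, pushed off parallel to
$B$ in the diagram. It has $O(T)$ components, and it takes part in at
most $4R+O(T)$ crossings of $L_n\cup Z$. By changing some of these
crossings we make $Z$ an unlink split from~$L_n$. Hence
$\dist(L_n,L_n\cup Z)\leq CR+O(T)$.

Next perform a saddle move at each end point of~$A$. This turns
$L_n\cup Z$ into the union of $L_n'$ and the boundaries of thin ribbons
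along the components of~$B$. The ribbons are embedded discs and annuli
disjoint from~$L_n'$, so their boundaries can be removed with $O(T)$
moves.
\end{proof}

\subsection{Passing to a cable}
Let $\Lambda$ be a framed oriented link with components~$\Lambda_j$.
Write $(\ell_{jk})$ for its linking matrix, with the framings on the
diagonal. The \textbf{cable} $\Lambda(m_j)$ consists of $m_j$ parallel
copies of each~$\Lambda_j$. It is again a framed link.

\begin{lem}
\label{lem:cable}
If $r$ is small, there is a framed link~$\Lambda$, independent of~$n$,
with one component for each tube, such that for large~$n$
\[ \dist\bigl(L_n',\Lambda(m_j)\bigr)\leq C\varepsilon T^2
\quad\text{and}\quad
\Bigl|\sum_{j,k}\ell_{jk}\nu(D_j)\nu(D_k)-\Hel(\mu)\Bigr|\leq C\varepsilon.\]
\end{lem}

\begin{proof}
In each slab, the tubes arrive in disjoint discs and leave in disjoint
discs. We match each arriving disc with a leaving one. Where a tube
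passes through the slab, we use the identity. At the end of $V_j$ we use
$P^{-1}\colon P(D_j)\rightarrow D_j$. These maps preserve orientation.
For small~$r$, all the discs are convex, and each matching map is
$C^1$-close to its linearisation at the central point.

Realise the matching by a motion of disjoint discs across the slab, in
four steps.
\begin{itemize}
\item[(1)] Shrink each arriving disc by a large factor towards its
central point.
\item[(2)] Translate the small discs to the central points of their
partners, along paths of two straight segments in general position.
\item[(3)] On each small disc, deform the identity into the rescaled
matching map.
\item[(4)] Expand the discs again.
\end{itemize}
In step~(3), we first join the identity to the linearisation by three
straight segments in $\mathrm{GL}^+(2,\R)$, using polar decomposition.
Then we interpolate linearly between the linearisation and the map.

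The traces of these motions close up the tubes to disjoint solid tori
$D_j\times S^1$. Their cores, with the product framing, form~$\Lambda$.
The strands close up to the cable $\Lambda(m_j)$.

The whole motion has a bounded number of stages, and in each stage every
point moves along a straight line at constant speed. So in a generic
planar projection, any two strings of the resulting braid cross a bounded
number of times. The same is true for the braid of $L_n'$ in this slab,
whose strings can be straightened to at most two segments each. Thus both
braids have at most $CN_Q^2$ crossings, and they induce the same matching
of end points.

A crossing in a braid is created or removed by one saddle move. The first
inequality therefore follows from Proposition~\ref{prop:tubes}~(ii). For
the same reason, $\sum_il_i$ differs by at most $C\varepsilon T^2$ from
the corresponding sum for the cable, which is
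$\sum\ell_{jk}m_jm_k+O(T)$. Now apply
Proposition~\ref{prop:tubes}~(iii).
\end{proof}

\subsection{Cables and the Hopf invariant}
Deleting a component of $H_d$ takes $O(|d|)$ moves. Consequently,
\begin{equation}
\label{eqn:hopf}
\dist(H_d,H_{d'})\leq C\bigl|d|d|-d'|d'|\bigr|.
\end{equation}

\begin{lem}
\label{lem:pontryagin}
Let $\Lambda$ be a fixed framed link. Suppose that
$m_j/T\rightarrow\nu_j$, and put $h=\sum\ell_{jk}\nu_j\nu_k$. If
$d|d|/T^2\rightarrow h$, then $\dist(\Lambda(m_j),H_d)=o(T^2)$.
\end{lem}

\begin{proof}
Fix a large integer~$q$. Put $q_j=\lfloor q\nu_j\rfloor$ and
$m=\lfloor T/q\rfloor$. In the diagram obtained from a fixed diagram
of~$\Lambda$, each component of $\Lambda(m_j)$ takes part in $O(T)$
crossings. So $\Lambda(m_j)$ is within distance $O(T^2/q)+o(T^2)$ of the
$m$-fold cable of $\Lambda(q_j)$.

By Pontryagin's theorem \cite[\S7]{miln}, framed links in $S^3$ are
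classified up to framed cobordism by their Hopf invariant. This is the
sum of all entries of the linking matrix. For $\Lambda(q_j)$ it equals
$q^2h+O(q)$. By changing the framing of one component by $O(q)$, we make
it equal to $e|e|$ for an integer~$e$. This moves the $m$-fold cable by a
distance $O(qm^2)=O(T^2/q)$.

The link $H_e$, framed by neighbouring fibres, also has Hopf invariant
$e|e|$, and its $m$-fold cable is~$H_{em}$. Take $m$ parallel copies of a
framed cobordism between the two links. For fixed $q$ this amounts to
$O(m)$ moves. Finally, $em|em|=hT^2+O(T^2/q)$. Apply \eqref{eqn:hopf} and
let $q\rightarrow\infty$.
\end{proof}

\subsection{The lower bound}
We use Rudolph's slice-Bennequin inequality~\cite{rudo}, which rests on
the work of Kronheimer--Mrowka~\cite{krmr}. Suppose that the closure of a
braid with $N$ strings and exponent sum $w$ bounds a smooth oriented
surface $S$ in the $4$-ball, without closed components. Then
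\begin{equation}
\label{eqn:rudolph}
-\chi(S)\geq|w|-N.
\end{equation}
The link $H_d$ is the closure of a full twist on $|d|$ strings, with
exponent sum $d|d|-d$.

\begin{proof}[Proof of Theorem~\ref{thm:main}~(a) and~(c)]
Lemmas \ref{lem:stray}, \ref{lem:cable} and~\ref{lem:pontryagin},
together with~\eqref{eqn:hopf}, give
$\dist(L_n,H_{d_n})\leq C\varepsilon T^2$ for large~$n$. This proves the
first claim in~(a).

By \eqref{eqn:rudolph} and the surfaces of section in~\cite{agz}, we have
$2g_4(H_d)=d^2+O(|d|)$. The slice genera of two links differ by at most a
constant times the sum of their distance and their numbers of components.
This gives the second claim.

For (c), let $F$ be a connected Seifert surface of $L_n$ of minimal
genus. Choose a smooth function $F\rightarrow[0,1]$ that equals $1$
exactly on $L_n^+$ and $0$ exactly on~$L_n^-$. Its graph in
$S^3\times[0,1]$ is a cobordism between $L_n^+$ and the reverse
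of~$L_n^-$.

Choose integers $d^\pm$ with $d^\pm|d^\pm|/T^2\rightarrow\Hel(\mu^\pm)$,
and apply (a) to both sublinks. Hopf links are isotopic to their
reverses. So we obtain a cobordism between $H_{d^+}$ and $H_{d^-}$ with
$-\chi\leq2g(L_n)+o(T^2)$. It has $o(T^2)$ closed components, which we
discard.

Remove from $S^3\times[0,1]$ a neighbourhood of an arc that joins the two
ends and misses the cobordism. This leaves a surface in the $4$-ball
bounded by the split union of $H_{d^+}$ and~$H_{-d^-}$.
By~\eqref{eqn:rudolph},
\[ \liminf_{n\rightarrow\infty}\frac{2g(L_n)}{T^2}\geq
\Hel(\mu^+)-\Hel(\mu^-).\]
Since $G$ is symmetric and $\mu=\mu^++\mu^-$, the mixed terms cancel in
the following computation:
\[ \Hel(\mu^+)-\Hel(\mu^-)=\int\psi\,\rmd\mu^+-\int\psi\,\rmd\mu^-
=\int\lambda\,\rmd\mu^+-\int\lambda\,\rmd\mu^-=\Abs(\mu).\]
Together with (b), this proves~(c).
\end{proof}

\section{Examples}
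\subsection{Sorted and unsorted links}
\begin{ex}
\label{ex:random}
Let $\mu$ be diffuse and $T$ large. Let $\sigma(x)$ be the minimum of
$\sqrt T$ and the period of~$x$, which is infinite for non-periodic
points. Choose points by a Poisson process of intensity $T\mu/\sigma$,
and follow the orbit of each for the time~$\sigma$. Close up the
non-closed segments through independent random points of~$S^3$.

The expected time measure is $T\mu$, and the integral of a bounded
function has variance $O(T^{3/2})$. The expected number of closing arcs
is $O(\sqrt T)$. By Lemma~\ref{lem:closing}~(i), conditions (L1) and (L2)
hold in probability. The sign of $\lambda$ at the chosen points sorts the
links. So for these random links, $2g/T^2$ tends to $\Abs(\mu)$ in
probability.
\end{ex}

\begin{rem}
The hypothesis in Theorem~\ref{thm:main}~(c) cannot simply be dropped.
Suppose that $\mu$ is a weak limit of diffuse ergodic probability
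measures. Corollary~\ref{cor:ergodic} and a diagonal argument give knots
approximating $\mu$ with $g-g_4=o(T^2)$. For these, $2g/T^2$ tends to
$|\Hel(\mu)|$, even if $\lambda$ changes sign.
\end{rem}

\subsection{Volume-preserving flows}
\label{subsection:volume}
Let $X$ preserve a volume form~$\mu$. We discard the zero set of~$X$,
which does not affect any of the integrals.

\begin{prop}
If $\alpha$ is any $1$-form with $\rmd\alpha=i_X\mu$, then $\lambda$ is
the time average of $\alpha(X)$. Moreover,
\[ \Hel(\mu)=\int_{S^3}\alpha\wedge\rmd\alpha
\quad\text{and}\quad
\Abs(\mu)=\inf_{\rmd\alpha=i_X\mu}\int_{S^3}|\alpha\wedge\rmd\alpha|.\]
\end{prop}

\begin{proof}
We have $\psi=\alpha_0(X)$ for the continuous $1$-form
\[ \alpha_0(v)=\int\kappa(\theta)\det\bigl(x,X(x),y,v\bigr)\,\rmd\mu(x),
\qquad v\in T_yS^3.\]
The integral of $\alpha_0$ over a loop is the mean flux of $X$ through
the curtain of the loop. By Stokes's theorem, this equals the integral
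of~$\alpha$. So $\alpha-\alpha_0$ is the differential of a
$C^1$-function, and $\alpha(X)$ has the same time average as~$\psi$.

Since $\alpha\wedge\rmd\alpha=\alpha(X)\mu$, this gives the formula for
the helicity, as well as $\Abs(\mu)\leq\int|\alpha\wedge\rmd\alpha|$. The
infimum is approached by the primitives
$\frac1S\int_0^S\varphi_t^*\alpha\,\rmd t$ as $S\rightarrow\infty$.
\end{proof}

\subsection{Reeb flows and Seifert fibrations}
For the Reeb flow of a positive contact form $\alpha$ and
$\mu=\alpha\wedge\rmd\alpha$, the proposition gives $\lambda=1$. We
obtain a degree-genus formula for all Reeb flows on the $3$-sphere, tight
or overtwisted, ergodic or not.

\begin{cor}
If the links $L_n$ approximate the Liouville measure of a positive
contact form $\alpha$ on~$S^3$, then
\[ \lim_{n\rightarrow\infty}\frac{2g(L_n)}{T_n^2}=
\lim_{n\rightarrow\infty}\frac{2g_4(L_n)}{T_n^2}=
\int_{S^3}\alpha\wedge\rmd\alpha.\qed\]
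\end{cor}

For the Seifert fibration of $S^3$ with multiplicities
$\alpha_1,\alpha_2$ and regular period~$1$, every diffuse probability
measure has $\lambda=\alpha_1\alpha_2$. Theorem~\ref{thm:main} then
recovers the leading term of the genus
$\bigl((k\alpha_1-1)(k\alpha_2-1)+1-k\bigr)/2$ found in~\cite{alge}.

\begin{ex}
Multiply the Hopf field of period $1$ by a function $f$ on the base
sphere. Normalise the volume of $S^3$ and the area of $S^2$ to~$1$. Then
$\lambda=f\int f$, so that
\[ \Hel=\Bigl(\int f\Bigr)^2
\quad\text{and}\quad
\Abs=\Bigl|\int f\Bigr|\int|f|.\]
Thus the asymptotic genus is not a function of the helicity. The formula
matches the sections with boundary components of both signs
in~\cite{alge}. For $d=b_+-b_->0$, a $d$-section bounded by $b_+$
positive and $b_-$ negative Hopf fibres has Euler characteristic
$-(b_+-b_-)(b_++b_--2)$.
\end{ex}

\end{document}
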